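\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\title[Rational maps with a marked cycle]{A general type theorem for rational maps with a marked cycle}
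\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M_d(n)$ be the moduli space of rational maps of degree $d$ with a marked point of exact period $n$. A conjecture of Doyle and Silverman predicts that $M_d(n)$ is of general type once $n$ is large in terms of $d$. For every $d\ge4$ we find the exact range of periods $n\ge3$ in which this happens: $M_d(n)$ is rational if $n\le 2d+1$, and is of general type for all $n\ge 2d+2$. As an application, the Bombieri--Lang conjecture implies that over any number field, $2d+1$ is the greatest length of a rational cycle occurring for a Zariski dense set of maps of degree $d$.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\Q(z)$ be a rational function of degree $d\ge2$. A point of $\PP^1$ has \emph{period} $n$ if it first returns to itself after $n$ applications of $f$; for example, $0$ has period 3 under $1-1/z^2$. Once the points $z_i$ of a cycle have been chosen, each condition $f(z_i)=z_{i+1}$ is linear in the $2d+2$ coefficients of $f$. Rational cycles of length up to $2d+1$ can therefore be produced by interpolation, whereas the points of a longer cycle must be in special position.

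Conjugacy classes of pairs consisting of a map of degree $d$ and a point of period $n$ form a variety $M_d(n)$ of dimension $2d-2$, an open subset of a moduli space constructed by Manes \cite{Ma}. The following statement is the case of a single cycle on $\PP^1$ in a conjecture of Doyle and Silverman \cite[Conj.~10.6]{DS}.

\begin{conj}\label{conj}
Fix $d\ge2$. Then $M_d(n)$ is of general type for all sufficiently large $n$.
\end{conj}

The analogous question for one-parameter families is well studied. Bousch \cite{Bo} and Morton \cite{Mo} computed the genera of the curves of periodic points of $z^2+c$, Doyle and Poonen \cite{DP} showed that their gonalities tend to infinity, and Ji and Xie \cite{JX} have recently treated the growth of genus and gonality in general one-parameter families. Less is available in higher dimension. Blanc, Canci and Elkies \cite{BCE} proved that the surface $M_2(n)$ is rational for $n\le5$ and of general type for $n=6$, and Diaz \cite{Di} classified the surfaces attached to other unions of cycles with at most six points. Both papers work with explicit equations. We know of no published result on the Kodaira dimension of $M_d(n)$ with $d\ge3$ and $n\ge2d+2$. We consider here a more precise form of Conjecture \ref{conj}.

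\begin{prob}\label{prob}
For fixed $d$, determine the Kodaira dimension of $M_d(n)$ for every $n\ge3$.
\end{prob}

Our main result solves this problem in all degrees $d\ge4$. It shows that $M_d(n)$ is of general type as soon as interpolation stops applying.

\begin{thm}\label{main}
Let $d\ge4$ and $n\ge3$. The variety $M_d(n)$ is rational over $\Q$ if $n\le 2d+1$, and is of general type if $n\ge2d+2$.
\end{thm}

The first assertion is elementary; compare \cite{BCE} for $d=2$ and \cite{In} for polynomials. The second has the following arithmetic consequence, in which $\Rat_d$ denotes the space of all maps of degree $d$.

\begin{thm}\label{density}
Let $d\ge4$ and $n\ge3$, let $k$ be a number field, and assume the Bombieri--Lang conjecture. The maps in $\Rat_d(k)$ having a $k$-rational point of period $n$ are Zariski dense in $\Rat_d$ if and only if $n\le2d+1$.
\end{thm}

The proof of Theorem \ref{main} is a Riemann--Hurwitz calculation in dimension $2d-2$. Forgetting the cycle gives a map which ramifies where the multiplier $\lambda$ of the cycle equals 1. A volume form pulled back along this map may thus be divided by $1-\lambda$, and this leads to an explicit pluricanonical form $\omega$ on $M_d(n)$. We must show that $\omega$ has no poles on a smooth compactification, and that it vanishes wherever the cycle degenerates. We do not construct a compactification. Instead, for an arbitrary divisorial valuation, we bound the order of $\omega$ from below by an integral of ramification data over a tree, minus a defect. The defect measures the failure of Thurston's contraction principle at the boundary, and much of the work goes into bounding it.

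Several of the tools are borrowed. The contraction principle is due to Thurston \cite{DH}, and its use for transversality to Epstein \cite{Ep}; see also \cite{BT}. The study of degenerating covers through trees goes back to Harris and Mumford \cite{HM}. It was applied to dynamical moduli spaces by Ramadas and Silversmith \cite{RS}, and we phrase it in terms of Puiseux series, following Kiwi \cite{Ki}.

The plan of the paper is the following. In \S\ref{prelim} we define $\omega$ and give a criterion for general type. The basic estimate for its order is proved in \S\ref{val}, the defect is bounded in \S\ref{action}, and the ramification data are estimated in \S\ref{ram}. These results are combined in \S\S\ref{small}--\ref{large} to prove Theorem \ref{main}. Theorem \ref{density} is deduced in \S\ref{dens}, and \S\ref{rest} comments on the degrees 2 and 3, which we do not treat.

\section{Preliminaries}\label{prelim}

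Let $n\ge3$. Let $\tilde Y$ be the variety of tuples $(f,(z_i)_{i\in\Z/n\Z})$ with $f\in\Rat_d$, the $z_i$ distinct, and $f(z_i)=z_{i+1}$. Set $Y=M_d(n)=\tilde Y/\PGL_2$. We identify $Y$ with any \emph{slice} of $\tilde Y$ obtained by giving three of the $z_i$ constant values, and we write $A=\{z_i\}$ and $f=F_0/F_1$. Tangent vectors to $\Rat_d$ at $f$ have the form $\dot f=G/F_1^2$ with $\deg G\le2d$.

Every component of $\tilde Y$ has dimension at least $2d+1$ and has finite fibers over $\Rat_d$, so it dominates $\Rat_d$. The Galois group of the generic map acts transitively on its points of period $n$ \cite{Fak}. Hence $Y$ is geometrically irreducible of dimension $2d-2$.

\begin{lem}\label{interp}
If $n\le2d+1$, then $Y$ is rational over $\Q$. If $n\ge2d+1$, then its function field is generated by the cross-ratios of the $z_i$.
\end{lem}
\begin{proof}
A nonempty fiber of $Y\to M_{0,n}$ is an open subset of a linear space. Its tangent space is given by the equations $G(z_i)=0$, so it has dimension $\max(0,2d+1-n)$. For $n\le 2d+1$ the map is therefore dominant with rational generic fiber, and for $n\ge2d+1$ it is injective.
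\end{proof}

Until the end of \S\ref{large} we work over $\C$, assume that $d\ge4$ and $n\ge2d+2$, and put
\[N=n-1,\qquad \beta=\frac{n-2}{2d}\ge1,\qquad \gamma=\frac{d-1}{N}.\]
Let $R$ be the resultant of $F=(F_0,F_1)$, and let
\[\lambda=\prod_i f'(z_i),\qquad \mu=\prod_iF_1(z_i),\qquad V=\prod_{i<j}(z_i-z_j).\]
Let $dF$ be the standard form of top degree on $\PP^{2d+1}$, which is homogeneous of degree $2d+2$ in $F$, and let $dg$ be an invariant volume form along the conjugation orbits. Define
\begin{equation}\label{omega}
\alpha=\frac{dF/dg}{R\,(1-\lambda)},\qquad \omega=\frac{R^\beta V^\gamma}{\mu}\,\alpha .
\end{equation}
In terms of lifts $Z_i\in\C^2$ we have $V=\prod\det(Z_i,Z_j)$ and $\mu=\prod\mu_i$, where $F(Z_i)=\mu_iZ_{i+1}$. Thus $\omega$ is $\operatorname{SL}_2$-invariant and has degree 0 in $F$ and in each $Z_i$. A power of $\omega$ is therefore a rational pluricanonical form on $Y$, and $\omega$ has a rational order along every divisor. The form $\alpha$ is an ordinary rational form of top degree on $Y$ once a slice and a scaling of $F$ have been chosen.

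For a finite set $B\subset\PP^1$, let $\cQ(B)$ be the space of quadratic differentials with at most simple poles, all in $B$. It is the cotangent space of $M_{0,B}$, with $q$ corresponding to $\sum_{b\in B}\Res_b(q)\,db$. We recall the contraction principle \cite{DH,Ep}: if $q\ne0$ has at most simple poles and $f_*q=q$, then $f$ is a Latt\`es map, $q$ has exactly four poles, and $f$ maps the set of poles into itself. Since $A$ is a single cycle of length greater than 4, the operator
\[\nabla q=q-f_*q\]
is injective on $\cQ(A)$. The next lemma is an instance of Epstein's transversality argument.

\begin{lem}\label{smooth}
The variety $Y$ is smooth, and $\omega$ is regular on $Y$.
\end{lem}
\begin{proof}
A linear relation among the differentials of the functions $f(z_i)-z_{i+1}$ is a vector $(a_i)\ne0$ such that $a_i=a_{i+1}f'(z_i)$ and $\sum a_{i+1}\dot f(z_i)=0$ for all $\dot f$. Then no $a_i$ vanishes, and $\sum a_i\zeta(z_i)=0$ for every vector field $\zeta=\dot f/f'$ with poles bounded by the ramification divisor. By the residue theorem, $q=\sum a_i\,dz^2/(z-z_i)$ belongs to $\cQ(A)$ and vanishes on the ramification divisor. Hence $f_*q$ belongs to $\cQ(A)$ and has the same residues as $q$, which contradicts the injectivity of $\nabla$. The equations of $\tilde Y$ are thus transverse, and the Poincar\'e residue $dF/(1-\lambda)$ is regular. Finally, $R$, $V$ and $\mu$ do not vanish on $\tilde Y$.
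\end{proof}

\begin{prop}\label{criterion}
Let $X$ be a smooth projective model of $Y$. Suppose that $\ord_E\omega\ge0$ for every prime divisor $E$ of $X$, with strict inequality whenever some cross-ratio of the $z_i$ has nonzero order along $E$. Then $Y$ is of general type.
\end{prop}
\begin{proof}
A sufficiently divisible power of $\omega$ is regular on $X$, and remains so when multiplied by any cross-ratio. By Lemma \ref{interp}, the corresponding pluricanonical map is birational onto its image.
\end{proof}

\section{An estimate in valuation theory}\label{val}

Fix a prime divisor $E$ of $X$. Choose coordinates $t,x_2,\dots,x_{2d-2}$ at a general point of $E=\{t=0\}$, and restrict to the arc $x_2=\dots=x_{2d-2}=0$. We obtain a map $f$ and a cycle $A$ defined over the field of convergent Laurent series. Let $\K$ be the algebraic closure of this field, with $v(t)=1$ and $|\cdot|=\exp(-v)$. The point is chosen so that each of the finitely many algebraic functions on $X$ used below is locally a power of $t$ times a holomorphic unit in the $x_i$ and a root of $t$. In particular $f$ has $2d-2$ distinct critical values, none in $A$. Let $B$ be the union of $A$ and the set of critical values.

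\subsection{The tree of the cycle}

Let $\HH$ be the metric tree of points of types II and III in the Berkovich line over the completion of $\K$; see \cite{BR,Fab} for the facts we use. Every point has $d$ preimages $x$, counted with their local degrees $k(x)$. Paths can be lifted through $f$, and in each direction $f$ multiplies lengths by the degree in that direction. At a point of type II, the action on directions is a complex rational map $\tilde f_x$ of degree $k(x)$. A point of type III has exactly two \emph{sides}. Integrals are taken with respect to length, so only points of type III contribute, and
\begin{equation}\label{push}
\int \psi(x)\,dx=\int\sum_{x\mapsto y}\frac{\psi(x)}{k(x)}\,dy .
\end{equation}

Let $T\subset T_B$ be the subtrees spanned by $A$ and $B$. The tree $T$ has $n$ infinite \emph{legs}, and its branch points are joined by \emph{edges} of positive integer length. Let $T^\circ$ be the union of the edges. It is empty exactly when all cross-ratios of the $z_i$ have valuation 0.

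Choose a vertex $\xi$ of $T$ at which no direction contains more than $n/2$ points of $A$. We use a slice in which three points of $A$, lying in different directions at $\xi$, are general complex numbers. Then $\xi$ is the Gauss point, and $0$ and $\infty$ lie in general directions. We scale $F$ so that the least valuation of a coefficient is 0.

For $x$ of type III, let $D_x$ be the side not containing $\xi$. Let $K(x)\le n/2$ be the number of points of $A$ in $D_x$, and $s(x)$ the number of preimages of $\xi$ in $D_x$, with multiplicity. The valuation of the chordal distance between two points is the length of the common part of their paths from $\xi$. The forms $F_0$ and $F_1$ are primitive, and their roots lie in distinct general directions at the preimages of $\xi$. Hence
\begin{equation}\label{vals}
\begin{gathered}
v(V)=\int\binom K2,\qquad v(\mu)=\int Ks,\\
v(R)=\int s^2,\qquad v(\Disc F_1)=\int s(s-1).
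\end{gathered}
\end{equation}
Moreover $\int_Ts$ is an integer, since the integral of $s$ from $\xi$ to $x\in T$ is $-\log|F_1|_x$.

For $y$ of type III, the components of the complement of $f^{-1}(y)$ will be called \emph{pieces}. A piece is \emph{inner} if it maps to $D_y$, and \emph{outer} otherwise. The pieces are the vertices of a bipartite tree whose edges are the preimages of $y$. Let $p,p'$ be the numbers of inner and outer pieces, and let $a,a'$ be the numbers of those which meet $T$. Put
\[r=r(y)=\sum_{x\mapsto y}\frac{k(x)-1}2=\frac{d-p-p'+1}2 .\]
For $x\mapsto y$, set $\sgn(x)=1$ if the piece of $D_x$ adjacent to $x$ is inner, and $\sgn(x)=-1$ otherwise.

\subsection{The defect}

For $q=\varphi(z)\,dz^2$, let $|q|_x=|\varphi|_x\operatorname{rad}(x)^2$ and $\|q\|=\sup_\HH|q|_x$. These do not depend on the coordinate. As the residue characteristic is 0, we have $|f^*q|_x=|q|_{f(x)}$ and $|f_*q|_y\le\max_{x\mapsto y}|q|_x$.

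List the points of $B$ as $b_1,b_2,\dots$, starting with the three constant points and ending with the critical values. For $j\ge4$ put $l_j=\max_{i<j}v(b_j-b_i)$.

\begin{lem}\label{basis}
The space $\cQ(B)$ has an orthonormal basis $(q_j)_{j\ge4}$, where $q_j\in\cQ(\{b_1,\dots,b_j\})$ is the logarithmic differential of a cross-ratio and $v(\Res_{b_j}q_j)=-l_j$.
\end{lem}
\begin{proof}
Let $c$ be an earlier point nearest to $b_j$. Choose $c'\in\{b_1,b_2,b_3\}$ at distance 1 from both, and let $c''$ be a third earlier point. The differential
\[q_j=\Big(\frac1{z-b_j}-\frac1{z-c''}\Big)\Big(\frac1{z-c}-\frac1{z-c'}\Big)dz^2\]
has norm at most 1 and the required residue. Every $q\in\cQ(\{b_1,\dots,b_j\})$ satisfies $|b_j-c|\,|\Res_{b_j}q|\le\|q\|$, so orthonormality follows by induction.
\end{proof}

The map $\nabla:\cQ(A)\to\cQ(B)$ is injective and has norm at most 1. Thus there are orthonormal bases in which it is diagonal, with entries $t^{h_1},\dots,t^{h_{n-3}}$ and $h_i\ge0$. We call $\delta=\sum h_i$ the \emph{defect}.

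\begin{prop}\label{order}
We have
\[\ord_E\alpha+1\ge\int s+\int\Big(r+p-1_{T_B}(y)-\sum_{x\mapsto y,\ x\notin T}\frac1{k(x)}\Big)dy-\delta .\]
\end{prop}
\begin{proof}
The critical values are local coordinates on the quotient of $\Rat_d$ by precomposition. Let $\Omega$ be the product of their differentials with an invariant volume form along the orbits of precomposition. Write $J=F_0'F_1-F_0F_1'=J_0\prod(z-c_j)$. The map $\dot F\mapsto G$ has determinant $\pm R$, the orbits are tangent to the multiples of $J$, and the critical values vary by $G(c_j)/F_1(c_j)^2$. Since $J_0^d\prod F_1(c_j)=\pm R\Disc F_1$, we obtain, up to a constant,
\begin{equation}\label{hurw}
\Omega=\frac{R\prod_{i<j}(c_i-c_j)}{J_0^3\prod F_1(c_j)^2}\,dF=\frac{(\Disc J)^{1/2}}{R\,(\Disc F_1)^2}\,dF .
\end{equation}

Consider tuples $(f,(z_i'),(z_i))$ with $f(z_i')=z_{i+1}$. The residue of the form $\Omega\wedge\bigwedge dz_i=\pm\lambda\,\Omega\wedge\bigwedge dz_i'$ along $\tilde Y=\{z_i'=z_i\}$ is $\pm\lambda\Omega/(1-\lambda)$. Let $\alpha'$ be its quotient by $dg$. Imposing first the three equations which belong to the slice removes the volume form of precomposition, and division by $dg$ removes three of the $dz_i$. What remains is a space \'etale over $M_{0,B}$, the form $\bigwedge_{j\ge4}db_j$, and $n-3$ equations. The coderivative of the map to $(z_i')\in M_{0,A}$ is $f_*$ \cite{DH}, so these equations have differentials $\nabla(dz_i)$. Thus $\alpha'$ is the quotient of $\bigwedge db_j$ by $\bigwedge\nabla(dz_i)$.

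By Lemma \ref{basis}, an element of norm 1 in $\cQ(B)$ restricts on $X$ to a combination of $dt/t$ and the $dx_i$ with integral coefficients. Hence $\ord_E\alpha'+1\ge l-\delta$, where $l$ is the sum of the $l_j$ over the critical values. By \eqref{hurw},
\begin{equation}\label{raw}
\ord_E\alpha+1\ge l-v(\lambda)+2v(\Disc F_1)-\tfrac12v(\Disc J)-\delta .
\end{equation}

We now write each term as an integral. By the Riemann--Hurwitz formula, a piece $u$ of degree $d_u$ contains $d_u+\#\partial u-2$ critical points. Hence $D_x$ contains $c(x)=2s+\sgn(x)k-1$ critical points, and $D_y$ contains $d-j$ critical values, where $j=p-p'+1$. Therefore
\[l=\int\big(d-j-1_{T_B\setminus T}\big)\,dy,\qquad -v(\lambda)=\int\Big(\sum_{x\mapsto y,\ x\in T}\frac1k-1_T(y)\Big)dy .\]
For the second formula, cut each leg in the target at a large distance $C$ from $\xi$. This cuts the leg of $z_i$ in the source at distance $C-v(f'(z_i))$, and the integral is the difference of the lengths of the two truncated trees.

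Let $\iota(y)$ be 1 if $f(\xi)\in D_y$ and 0 otherwise. The least valuation of a coefficient of $J$ is the distance $\int\iota$ from $\xi$ to $f(\xi)$, so
\[\tfrac12v(\Disc J)=(2d-3)\int\iota+\int\binom c2 .\]
Also,
\[2s(s-1)-\binom c2=s-\frac{k^2}2-1-\sgn(x)\,k\Big(2s-\frac32\Big).\]
Each piece not containing $\xi$ lies in $D_x$ for exactly one of its boundary points $x$. So $p-\iota$ preimages of $y$ have sign $1$, and $\sum_{x\mapsto y}\sgn(x)=j-2\iota$. The components of the complement of an inner piece contain all $d$ preimages of $\xi$; summing over the inner pieces gives $\sum_{x\mapsto y}\sgn(x)s(x)=-d\iota$. By \eqref{push} and \eqref{vals}, the terms in $\iota$ cancel and
\[2v(\Disc F_1)-\tfrac12v(\Disc J)=\int s+\int\Big(\frac{3j-d}2-\sum_{x\mapsto y}\frac1k\Big)dy .\]
Substituting in \eqref{raw} and using $(d+j)/2=r+p$ completes the proof.
\end{proof}

\begin{lem}\label{offtree}
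The quantity
\[r+p-1_{T_B}(y)+\sum_{x\mapsto y,\ x\notin T}\frac{s(x)-1}{k(x)}\]
is at least $r+a-1$ if $y\in T$, and is nonnegative if $y\notin T$.
\end{lem}
\begin{proof}
A term of the sum is negative only when $s(x)=0$. In that case $D_x$ is an inner piece which misses $T$, and it contributes 1 to $p$. This proves the first assertion, and also the second unless all inner pieces are of this kind. If they are, the quantity is $\sum\big(\frac{k-1}2+1-\frac1k\big)-1_{T_B}(y)$, and some $k$ exceeds 1 when $y\in T_B\setminus T$.
\end{proof}

\section{The action of $f$ on quadratic differentials}\label{action}

The goal of this section is Proposition \ref{defect}, which bounds $\delta$ by lengths of segments of $T$. Let
\[\cM=\{q\in\cQ(A):\|\nabla q\|\le1\},\qquad U(q)=\{x\in\HH:|q|_x>1\}.\]
Given $q\ne0$, let $m(\vec v)$ be the rate at which $\log|q|$ decreases in the direction $\vec v$. Then $m(\vec v)-2$ is the number of zeros minus the number of poles of $q$ in that direction. At a point $x$ of type II it is also the order at $\vec v$ of the reduction $\tilde q_x$, which we normalize using a power of $t$. For $q\in\cQ(A)$, the function $\log|q|$ is convex on edges, and is strictly decreasing along legs and away from $T$. Hence every component of $U(q)$ contains a vertex of $T$.

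\begin{lem}\label{align}
Let $q\in\cM$. Then $|q|_{f(x)}=|q|_x$ on $U(q)$, and $f$ permutes the components of $U(q)$. If $f$ has degree $d_W$ on the component $W$, then $\tilde f_x^{\,*}\tilde q_{f(x)}=d_W\,\tilde q_x$ at every point $x\in W$ of type II.
\end{lem}
\begin{proof}
Put $\Theta=q/f^*q$ and give $t$ small complex values. The differentials of Lemma \ref{basis} have $L^1$ norm $O(\log|1/t|)$, so
\begin{equation}\label{mass}
\int_{\PP^1(\C)}|q|\Big(1-\operatorname{Re}\frac\Theta{|\Theta|}\Big)=\operatorname{Re}\int_{\PP^1(\C)}(q-f_*q)\frac{\bar q}{|q|}=O(\log|1/t|).
\end{equation}
Let $x\in U(q)$ be of type II. In a coordinate $z$ adapted to $x$ we have $q=t^{-h}(\tilde q_x+o(1))$ with $h>0$, and $\Theta=t^b(\tilde\Theta+o(1))$, locally uniformly outside a finite set. The first integrand in \eqref{mass} is nonnegative. Letting $t\to0$ with any fixed argument $\vartheta\in\mathbb R$, we find that $\exp(ib\vartheta)\tilde\Theta(z)$ is positive for almost all $z$. Hence $b=0$ and $\tilde\Theta$ is a positive constant. By continuity $|\Theta|=1$ on the closure of $U(q)$, and the constant depends only on the component of $x$.

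This proves the first assertion, and lifting paths shows that $f$ maps each component onto a component. Every $y\in U(q)$ has a preimage in $U(q)$, because $|f_*q|_y=|q|_y$. So the components are permuted. Finally, the trace of $\Theta$ under $f$ is $f_*q/q$, which reduces to 1 at $y$. As $|\Theta|<1$ at the preimages of $y$ outside $U(q)$, we obtain $d_W\tilde\Theta=1$.
\end{proof}

The boundary points of a component $W$ will be called its \emph{ends}. Each end has a rate $m\ge1$, and the sum of $m-2$ over all ends is $-4$. More precisely, $m(\vec v)-2$ is the sum of $m-2$ over the ends in the direction $\vec v$. An end with $m=1$ is a \emph{pole end}. There are at least four of these, and the open paths joining them form a subtree of $T$, the \emph{skeleton} of $W$.

The map $f$ takes ends to ends, dividing $m$ by the directional degree. In particular it takes pole ends to pole ends. Let $D$ be the product of the degrees $d_W$ around a cycle of components. We call the cycle, and its members, \emph{isometric} if $D=1$ and \emph{Latt\`es} if $D>1$.

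\subsection{Latt\`es cycles}

Let $\nu(y)$ denote the number of preimages of $y$ of local degree 2, so that $r\ge\nu/2$.

\begin{lem}\label{lattes}
In a Latt\`es cycle, each skeleton consists of a point or segment (the \emph{core}) on which $\log|q|$ takes its maximum $h$ on the cycle, and of four \emph{rays} of length $h$. Let $\cR$ be the union of the rays of the cycle.
\begin{enumerate}
\item[(a)] We have $\int_\cR\nu\ge4h$, and $\int_{\cR\setminus e}\nu\ge2h$ for every edge $e$.
\item[(b)] Suppose that two Latt\`es cycles, belonging to $q,q'\in\cM$, have rays which share a segment. Then they have the same cores, and their rays leave the cores in the same directions.
\end{enumerate}
\end{lem}
\begin{proof}
Let $g$ be the return map of a component. The ends with $m\ge3$ form a finite set which contains its preimage under $g$. If this set were nonempty, $g$ would permute it with all directional degrees equal to 1, giving $D=1$. So there are exactly four pole ends, and all other ends have $m=2$. This gives the shape of the skeleton, and $f$ maps rays isometrically onto rays.

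We claim that $D\ne2$. If the core is a point $x$, then $\tilde g_x$ lifts to the elliptic curve on which $\tilde q_x$ is a square, with derivative $\pm\sqrt D$. If it is a segment, then along it $\tilde q$ is a fixed multiple of $dz^2/z^2$, and $g$ multiplies lengths by the local degree $\sqrt D$. In both cases $D$ is a square.

Fix an irrational level of $\log|q|$ between $0$ and $h$. The four ray points of $f(W)$ at this level have $4d_W$ preimages in $W$, with multiplicity. Four of these are simple, and the others form $2d_W-2$ points of degree 2. Since $D>2$, we get the first inequality of (a). By convexity, at most two ray points at this level lie on $e$. If some $d_W\ge3$, at least $2d_W-2-2\lfloor d_W/2\rfloor\ge2$ points of degree 2 lie over the other ray points. Otherwise two components have $d_W=2$, and four distinct ray points have $\nu\ge1$. This proves (a).

For (b), we may move forward and assume that both rays are fixed pointwise by an iterate $g$. By Lemma \ref{align}, at each point of type II on a ray, $\tilde g$ is a M\"obius map with a real multiplier greater than 1 in the direction of the end. Its other fixed direction points to the core. The two rays therefore run together until one of them reaches its core, at a point $x$. There $\tilde g_x$ is not a M\"obius map: it would permute three or four poles and so have finite order, contrary to Lemma \ref{align}. Hence both rays start at $x$. The function $\varphi=\tilde q_x/\tilde q'_x$ is proportional to $\varphi\circ\tilde g_x$, so it is constant. Thus either both cores equal $\{x\}$, or they share an initial segment on which both reductions are multiples of $dz^2/z^2$. As $g$ fixes $x$ and expands lengths, an iterate maps this segment onto both cores. By Lemma \ref{align}, the two cycles have the same cores and proportional reductions on them.
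\end{proof}

\subsection{Isometric cycles}

Let $\Gamma\subset T$ be the union of the skeleta of all isometric components, for all $q\in\cM$. It is bounded, because $\cM$ is. All its points are periodic and have local degree 1. Each component of $\Gamma$ has a branch point, so there are finitely many components, and $f$ permutes them isometrically.

\begin{lem}\label{isom}\mbox{}
\begin{enumerate}
\item[(a)] If an iterate $g$ fixes a point $x\in\Gamma$ of type II, then $\tilde g_x$ has finite order. It is the identity if and only if $g$ fixes the component of $x$ in $\Gamma$ pointwise. This is the case if $\tilde g_x$ fixes a direction with $m=1$ for an isometric component containing $x$.
\item[(b)] The return map of an isometric component is not transitive on its pole ends.
\item[(c)] There is no point $y\in\Gamma$ on the leg of $z_i$ such that, for every $j$, the map $f^j$ takes $y$ to the leg of $z_{i+j}$ and preserves the direction along the leg.
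\end{enumerate}
\end{lem}
\begin{proof}
(a) Along a segment of $\Gamma$ fixed by $g$, the reduction of $g(z)/z$ in an annular coordinate is constant. So the multiplier of $\tilde g$ is constant along the segment, including at its endpoints. At a fixed branch point, $\tilde g$ permutes a finite set of at least three directions. It thus has finite order, and is the identity if it has a multiplier equal to 1. Hence the property $\tilde g=\mathrm{id}$ spreads from one point to the whole component. Conversely, it holds at a branch point if $g$ fixes the component pointwise, as some power of $g$ does. Finally, a map which preserves a quadratic differential and fixes a simple pole has multiplier 1 there.

(b) Suppose that the return map $g$ is transitive. It fixes the center $x$ of the skeleton and cyclically permutes the $j\ge2$ directions of the skeleton at $x$. So $\tilde g_x$ has order $j$. By (a) there are exactly $j$ pole ends, whence $j\ge4$. These $j$ directions have $m\ge1$, and all others have $m\ge2$. At the two fixed directions, the invariance of $\tilde q_x$ forces $j\mid m$. Thus $\tilde q_x$ has degree at least $-j+2(j-2)\ge0$, which is absurd.

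(c) Suppose that $y$ exists, and consider a cycle of skeleta containing its orbit. These are disjoint subtrees, so for one of them, say $\Sigma$, all the others lie in a single component of the complement of $\Sigma$. Take a pole end of $\Sigma$ outside this component, and a point $z_{i+j}$ beyond it. A skeleton which meets a leg contains the vertex of that leg. Hence the skeleton containing $f^j(y)$ can only be $\Sigma$, and our pole end is the image under $f^j$ of the pole end beyond $y$. So all pole ends of $\Sigma$, with at most one exception, lie in a single orbit. An exception would be fixed by the return map, which would then fix all pole ends by (a). Thus there is no exception, contrary to (b).
\end{proof}

\subsection{A bound for the defect}

\begin{prop}\label{defect}
There are finite unions of segments $\cP,\cR\subset T$, with no segment in common, and numbers $\ell,h\ge0$ such that
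\[\delta\le\int_\cP\frac{dy}{\per(y)}-\ell+h\]
and the following hold.
\begin{enumerate}
\item[(a)] The set $\cP\subset\Gamma$ is invariant under $f$. If $y\in\cP$ is of type III and has period $\per(y)$, then $f^{\per(y)}$ fixes both directions at $y$.
\item[(b)] If $\cP\ne\emptyset$, then $\ell>0$. Every edge meets $\cP$ in length at most $2\ell$.
\item[(c)] We have $\int_\cR\nu\ge4h$, and $\int_{\cR\setminus e}\nu\ge2h$ for every edge $e$.
\end{enumerate}
\end{prop}
\begin{proof}
The return map of a component of $\Gamma$ generates a finite group of isometries. If this group is nontrivial, let the \emph{axis} of the component be the set of points with nontrivial stabilizer. It is connected, since each fixed set is a subtree containing the center. If the group is trivial, let the axis be one branch point.

Let $\cP$ be the complement of the axes in $\Gamma$. We cut $\cP$ into paths running away from the axes, which we call \emph{strands}. Every direction leaving an axis starts a strand. At any later branch point the incoming strand continues in a direction in which $\Gamma$ extends farthest, and the other outgoing directions start new strands. All choices can be made compatibly with $f$, since the groups act freely off the axes. A set of representatives for the orbits of strands has total length $\int_\cP dy/\per(y)$. Let $\ell$ be the greatest length of a strand, or 0 if there is none. \emph{Discard} one orbit of strands of length $\ell$ which start on an axis. An open edge of $T$ contains no branch point of $\Gamma$, and each component of its intersection with $\Gamma$ reaches an endpoint of the edge. So it meets at most two strands. This gives (a) and (b).

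For $\eta>0$, let $\cV_\eta$ be the $\C$-span of those vectors of the diagonalizing basis of $\cQ(A)$ for which $h_i\ge\eta$. Then $\delta=\int_0^\infty\dim\cV_\eta\,d\eta$. Let $\eta$ be one of the positive $h_i$, and let $0\ne q\in\cV_\eta$. Then $\|q\|=1$ and $t^{-\eta}q\in\cM$. A direction with $m=1$ at a point where $|q|=1$ will be called a \emph{spoke} of $q$; it is a direction of $T$ at a vertex. In a fixed local coordinate $z$ at such a direction, the coefficient of $dz^2/z$ in the reduction is a linear form on $\cV_\eta$, and this form is nonzero at $q$. Therefore $\dim\cV_\eta$ is at most the size of any set of directions which contains a spoke of every $q$. We construct such a set. Let $\Pi$ be a component of $\{|q|=1\}$, and let $W\supset\Pi$ be the corresponding component of $U(t^{-\eta}q)$.

Suppose that $W$ is isometric. A path with $m\le1$ can always be continued with $m\le1$ until it reaches a pole end. So $\Pi\subset\Gamma$, and each spoke at $\Pi$ starts a path in $\Gamma$ of length at least $\eta$. If $\Pi$ is not contained in the axis, then a point of $\Pi$ farthest from the axis has at least two outgoing spokes, one of which starts a strand. If $\Pi$ is contained in the axis, all its spokes start strands by Lemma \ref{isom}(a). They form at least two orbits, by Lemma \ref{isom}(b) applied to $t^{-\eta'}q$ for small $\eta'>0$. In both cases some spoke starts a strand of length at least $\eta$ which has not been discarded. The images of a spoke are spokes, so it suffices to take one direction from each such orbit of strands.

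Suppose that $W$ is Latt\`es. Then $\Pi$ is its core, and its rays have length $\eta$. Sort the Latt\`es cycles which arise in this way, for all $\eta$ and $q$, according to their sets of spokes. From each of the finitely many classes choose a cycle with rays of greatest length. Let $h$ be the sum of these lengths, one for each class, and let $\cR$ be the union of the chosen rays. It suffices to take one spoke from each class whose length is at least $\eta$. Lemma \ref{lattes} gives (c). A ray shares no segment with $\Gamma$, since on a periodic ray the multiplier is not a root of unity.

The resulting bound for $\dim\cV_\eta$ extends to all $\eta>0$ by monotonicity. Integrating it gives the stated bound for $\delta$.
\end{proof}

\subsection{Orbits in $\cP$}\label{orbits}

We identify a side of a point of $T$ with the set $S\subset\Z/n\Z$ of indices of the points of $A$ which it contains. Call an edge \emph{cyclic} if every translate of one of its sides is a side of some edge. Two sides of the same size $K\le n/2$ are equal or disjoint. So the smaller side of a cyclic edge is a coset of the subgroup of order $K$. There are $n/K$ cyclic edges of this size if $K<n/2$, and one if $K=n/2$.

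For $y\in T$ of type III put $\chi(y)=1_{a\ge2}+1_{a'\ge2}$. If $\chi(y)=0$, then $y$ has a single preimage on $T$. If $S$ is a side of $y$, then $S-1$ is a side of this preimage. Suppose that $T^\circ\ne\emptyset$, and let $K_0$ be the maximum of $K$. We obtain the following alternative:
\begin{equation}\label{alt}
\text{the edges with $K=K_0$ are cyclic, or $\chi\ge1$ along one of them.}
\end{equation}

Now let $y_j=f^j(y)$ be an orbit of type III in $\cP$. Choose a direction at $y$, transport it by $f$, and let $S_j$ be the corresponding side of $y_j$. There are two possibilities.

If $S_{j+1}=S_j+1$ for all $j$, then by Lemma \ref{isom}(c) the orbit lies on cyclic edges of some size $K\ge2$. It visits all of them, and its period is at least $n/K$. We call such an orbit \emph{cyclic}.

Otherwise we call the orbit \emph{crossing}. Since $\#S_j$ is periodic, there is a step with $S_{j+1}\not\subset S_j+1$ and a step with $S_{j+1}\not\supset S_j+1$. At the first, two pieces over the chosen side of $y_{j+1}$ meet $T$: the one adjacent to $y_j$, and one on the other side of $y_j$. At the second, the same is true for the opposite side of $y_{j+1}$. Hence the sum of $\chi$ over a crossing orbit is at least 2.

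\section{Ramification data over a point of the tree}\label{ram}

Put $\rho=n/2d$ and $\theta=n/2N$, so that $\frac12<\theta\le\frac59$. Define
\[H(K,s)=s+\beta s^2-Ks+\frac dN\binom K2 .\]
Writing $P=dK/n$, we have
\begin{equation}\label{H}
H=\frac{s(d-s)}d+\rho(P-s)^2-\theta\,\frac{P(d-P)}d .
\end{equation}
Thus $H(K,s)=H(n-K,d-s)$. Also $H\ge0$ for integers $0\le K\le n$ and $0\le s\le d$. This is clear for $s\in\{0,d\}$, and otherwise completing the square gives $H\ge(1-\theta)s(d-s)/d-d/8N>0$.

By \eqref{omega}, \eqref{push}, \eqref{vals} and Proposition \ref{order},
\begin{equation}\label{global}
\ord_E\omega+1\ge\int\phi-\delta,
\end{equation}
where
\[\phi(y)=r+p-1_{T_B}(y)-\frac1N\binom{K(y)}2+\sum_{x\mapsto y}\frac{H(K(x),s(x))-1_{x\notin T}}{k(x)} .\]
Since $H(0,s)\ge s$, Lemma \ref{offtree} shows that $\phi\ge0$ off $T$, and that for $y\in T$,
\begin{equation}\label{crude}
\phi(y)\ge r+a-1-\frac1N\binom{K(y)}2+\sum_{x\mapsto y,\ x\in T}\frac{H(K(x),s(x))}{k(x)} .
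\end{equation}

\begin{prop}\label{local}
Let $y\in T$ be of type III, and put $K=K(y)$ and $\pi=K/n$.
\begin{enumerate}
\item[(a)] We have $\phi\ge r$ and $\phi\ge\chi/2$.
\item[(b)] If $\chi\ge1$ and $K>\beta+1$, then $\phi>(\chi+1)/2$.
\item[(c)] Suppose that $\chi=0$ and $K\mid n$. Then $\phi>\pi$ if $K=2$, and $\phi>2\pi$ if $K\ge3$.
\end{enumerate}
\end{prop}
\begin{proof}
For $x\mapsto y$, consider the side of $x$ containing the adjacent inner piece. Suppose that it contains $\sigma$ preimages of $\xi$ and $nP/d$ points of $A$. Put
\[\sigma'=d-k-\sigma\ge0,\qquad \tau=1-\sigma/d,\qquad P_0=\sigma+k\pi,\qquad\Delta=P-P_0 .\]
Over the boundary of an inner piece $u$, the sum of $\tau$ is 1 and the sum of $P-\sigma$ is $d\,\#(A\cap u)/n$. Hence $\sum_x\tau=p$ and $\sum_x\Delta=0$. Note that $\sigma=0$ exactly when $u$ is a \emph{disc}, that is, has one boundary point. Using \eqref{H} we find that $\phi+1=\sum_xG_x$, where
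\begin{equation}\label{G}
G_x=\frac{k+1}2+\frac kd\theta\pi(1-\pi)+\frac1k\Big(\frac{\sigma\sigma'}d+\rho\Delta^2-\theta\frac{P(d-P)}d-1_{x\notin T}\Big).
\end{equation}
We will use the numbers
\[\kappa=\theta\pi\le\tfrac5{18},\qquad b=0.4\Big(1-\frac1d\Big)\ge0.3,\qquad \epsilon=\tfrac98(1-\pi)^2-\tfrac18 .\]
They satisfy $\epsilon\ge\frac5{32}$ and $\epsilon+\kappa\ge\frac{13}{32}$. Set $G_x'=G_x-\frac{k-1}2-\frac kd\kappa$.

If $x\in T$, completing the square in $\Delta$ gives
\[G_x'\ge(1-2\kappa)\tau+\kappa+\frac1k\Big[(1-\theta)\frac{\sigma(d-\sigma)}d-\frac d{8N}\Big(1-\frac{2P_0}d\Big)^2\Big].\]
The bracket is at least $-\frac1{16}$. If $\sigma\ge1$, then $1\le P_0\le d-\frac12$, and the bracket is at least $(1-\frac1d)(\frac12-\frac{d+3}{8N})\ge b$.

If $x\notin T$, then $P\in\{0,d\}$ and $G_x'\ge\rho\Delta^2/k-k\theta\pi^2/d\ge0$. If in addition the adjacent inner piece meets $T$, then $P=d$. In that case $\Delta\ge d\tau(1-\pi)$ and $d\tau\ge k$, so
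\[G_x'-(1-2\kappa)\tau\ge d\tau\Big(\beta(1-\pi)^2-\frac{1-\theta}d\,\pi(2-\pi)\Big)\ge\epsilon .\]
Summing these inequalities, we obtain
\begin{equation}\label{fine}
\phi\ge r+\kappa-1+\sum_uC_u,
\end{equation}
where $u$ runs over the inner pieces meeting $T$. Here $C_u=\frac{15}{16}-\kappa$ for a disc, and otherwise
\[C_u=1-2\kappa+\sum_{x\in\partial u\cap T}\Big(\kappa+\frac b{k(x)}\Big)+\epsilon\,\#(\partial u\setminus T)\ge1-\kappa .\]
Note that $a'\ge2$ exactly when some $u$ has two boundary points on $T$. Note also that $K>\beta+1$ implies
\[K\ge3,\qquad N\le2d(K-1),\qquad \kappa>1/4d .\]
We distinguish four cases.

\emph{Case $a,a'\ge2$.} By \eqref{fine}, $\phi\ge r+\frac{15}{16}+b/k_1+b/k_2$, where $k_1,k_2$ are the degrees of two preimages. Since $\frac{k-1}2+\frac bk\ge b$, this is at least $\frac{15}{16}+2b>\frac32$.

\emph{Case $a\ge2$, $a'=1$.} By \eqref{fine}, $\phi\ge r+\frac78-\kappa>r+0.59$, which gives (a). It also gives (b) if $r>0$. If $r=0$ and either $a\ge3$ or some $u$ is not a disc, the bound improves by more than $\frac12$. There remain two discs of degree 1, containing $K_1$ and $K_2=K-K_1$ points. For $K\ge3$ we have $4\binom{K_1}2+4\binom{K_2}2>\binom K2$, so \eqref{crude} gives $\phi>1$.

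\emph{Case $a=1$, $a'\ge2$.} Here \eqref{fine} reads
\[\phi\ge r+(a'-1)\kappa+\sum_{x\in\partial u\cap T}\frac bk+\epsilon\,\#(\partial u\setminus T),\]
which gives (a). Assume that $K>\beta+1$. If $a'\ge3$, then $\phi\ge3b+2\kappa>1.2-0.7/d>1$. If some point of $\partial u\cap T$ has $k\ge2$, then $\phi\ge\frac12+\frac32b+\kappa>1.1-0.35/d>1$. If $\partial u\not\subset T$, then $\phi\ge2b+\frac{13}{32}>1$. Otherwise $u$ has just two boundary points, both of degree 1. By the symmetry of $H$, their contribution to \eqref{crude} is $H(K',s)+H(K'+K,s)$ for some $K'$ and some $0<s<d$. The minimum of this over real $K'$ is $s(d-s)/d+d(K^2-1)/4N$. Hence
\[\phi\ge1-\frac1d+\frac{(K-1)(K+2)}{2N}\ge1-\frac1d+\frac{K+2}{4d}>1 .\]

\emph{Case $a=a'=1$.} Let $k$ be the degree of the unique preimage on $T$. If $u$ is a disc, \eqref{crude} gives
\[\phi\ge r+\Big(\frac dk-1\Big)\frac{K-1}2\,\pi .\]
Otherwise \eqref{fine} gives $\phi\ge r+b/k+\epsilon\ge b+\epsilon$. This proves (a). It also proves (c) when $\pi\le\frac13$: for a disc, consider $k=1$, $k=2$ and $k\ge3$ in turn, and otherwise use $b+\epsilon\ge0.3+\frac38>\frac23$.

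Finally let $\pi=\frac12$. The preimage on $T$ has $P=d/2$ and $\Delta=(\sigma'-\sigma)/2$, so $\sigma\sigma'/d+\rho\Delta^2\ge(d-k)^2/4d$. Every other preimage $x$ has $|\Delta|\ge k(x)/2$. From \eqref{G} we get
\begin{equation}\label{half}
\phi\ge\frac{k-1}2+\frac{d-k}4\Big(\beta+\frac{1-\theta}k\Big).
\end{equation}
This exceeds 1, because $d\ge4$, $\beta\ge1$ and $1-\theta\ge\frac49$.
\end{proof}

\section{Order bounds for small clusters}\label{small}

We first treat divisors along which only a few points of the cycle come together. Here we use the fact that $\ord_E\alpha$ is an integer.

\begin{prop}\label{smallprop}
Suppose that $K\le\beta+1$ everywhere. Then $\ord_E\omega\ge0$, and the inequality is strict if $T^\circ\ne\emptyset$.
\end{prop}
\begin{proof}
Let $I=\int_T(r+a-1)$, and consider the integer $M=\ord_E\alpha+1-\int_Ts$. Proposition \ref{order} and Lemma \ref{offtree} give $M\ge I-\delta$. By \eqref{vals},
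\begin{equation}\label{smalleq}
\ord_E\omega+1=M+\int s\big(\beta s-\max(K-1,0)\big)+\gamma\,v(V),
\end{equation}
and the integrand is nonnegative by hypothesis.

For each size of cyclic edge take the least length of such an edge, and let $L\in\Z$ be the sum of these lengths. The hypothesis gives
\begin{equation}\label{room}
n-2K_0\ge2d-2,
\end{equation}
where $K_0=\max K$. In particular cyclic edges of size $K$ come in groups of $n/K$. Since $\frac nK\gamma\binom K2\ge\frac32$, we have $\gamma\,v(V)\ge\frac32L$. We claim that
\begin{equation}\label{claim}
\delta\le I+L,\quad\text{with equality only if } I=L=0 .
\end{equation}

For $y\in T$ put
\[w(y)=r+a-1+\frac12\Big(\sum_{x\mapsto y,\ x\in T^\circ}\frac1{k(x)}-1_{T^\circ}(y)\Big).\]
By \eqref{push}, $\int_Tw\le I$. We check that $w\ge\nu/4$. This is clear unless $y\in T^\circ$ and $a=1$. In that case the inner piece meeting $T$ has at most $d$ boundary points, and more than $d$ points of $A$ lie outside it. So one of its boundary points lies in $T^\circ$. The assertion follows since $\frac{k-1}2+\frac1{2k}-\frac12=\frac{(k-1)^2}{2k}$.

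Next we show that $w$ has sum at least 1 over a crossing orbit $(y_j)$. The terms $1_{T^\circ}(y_j)-1_{T^\circ}(y_{j+1})$ cancel in this sum. What remains of $w(y_{j+1})$ is nonnegative. It is at least 1 if $a\ge2$, and at least $\frac12$ if $y_{j+1}$ has a preimage in $T^\circ$ other than $y_j$. Suppose that $a=1$ along the orbit. By \S\ref{orbits}, some $y_j$ then has sign $-1$, and by Proposition \ref{defect}(a) at least two do. At such a step the inner piece $u$ adjacent to $y_j$ lies outside $D_{y_j}$. By \eqref{room}, at least $2d-2$ points of $A$ lie beyond the other boundary points of $u$, of which there are at most $d-1$. One of these has two points of $A$ beyond it. Since both $u$ and $D_{y_j}$ meet $A$, it lies in $T^\circ$. So two steps contribute at least $\frac12$ each.

Cyclic orbits contribute at most $L$ to $\int_\cP dy/\per(y)$, as each of them visits a shortest cyclic edge of its size. Proposition \ref{defect} now gives
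\[\delta\le\int_\cP w+L-\ell+\int_\cR w\le I+L-\ell .\]
If $\ell=0$, then $\cP=\emptyset$ and $\delta\le h\le I/2$. This proves \eqref{claim}.

Suppose that $T^\circ=\emptyset$. Then $L=0$ and $M\ge0$, so \eqref{smalleq} gives $\ord_E\omega+1\ge\beta\,v(R)$. This suffices if $v(R)\ge1$. If $v(R)=0$, then $f$ reduces to a map of degree $d$ and the $z_i$ have distinct reductions. The valuation then has its center in $Y$, and Lemma \ref{smooth} applies.

Suppose that $T^\circ\ne\emptyset$. We show that $I+L>0$. If $L=0$, then \eqref{alt} provides an edge with $K=K_0$ and $\chi\ge1$. Let $y$ lie on it. If $a\ge2$, then $w(y)\ge\frac12$. If $a=1$, each component of the complement of the inner piece contains fewer than $n-K_0$ points of $A$, and hence at most $K_0$. These components number at most $d$ and contain $n-K_0$ points in all. By \eqref{room}, two of them contain at least two points each, so again $w(y)\ge\frac12$. Thus $I>0$.

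By \eqref{claim}, the integer $M$ exceeds $-L$. Hence \eqref{smalleq} gives
\[\ord_E\omega\ge\gamma\,v(V)-L\ge\tfrac13\gamma\,v(V)>0 .\qedhere\]
\end{proof}

\section{Order bounds for large clusters}\label{large}

\begin{prop}\label{largeprop}
Suppose that $K_0=\max K$ exceeds $\beta+1$. Then $\ord_E\omega>0$.
\end{prop}
\begin{proof}
By \eqref{global} it suffices to show that $\int\phi-\delta>1$. For $y\in T$ define
\[\psi(y)=\begin{cases}K(y)/n&\text{if $\chi(y)=0$ and $y$ lies on a cyclic edge},\\ \chi(y)/2&\text{otherwise}.\end{cases}\]
By \S\ref{orbits}, $\psi$ has sum at least 1 over every orbit in $\cP$. Hence
\begin{equation}\label{charge}
\delta\le\int_\cP\psi-\ell+h .
\end{equation}
Recall that $\phi\ge0$ everywhere. By Proposition \ref{local} we have $\phi\ge\psi$ and $\phi\ge\nu/2$ on $T$.

Suppose first that the edges of size $K_0$ are cyclic and that $K_0<n/2$. There are $n/K_0$ of them, each of length at least 1. By \eqref{charge} and Proposition \ref{defect}(c), $\delta\le\int_\cP\psi+\frac12\int_\cR\phi$. Therefore
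\[\int\phi-\delta\ge\int_T\min(\phi-\psi,\ \phi/2).\]
By Proposition \ref{local}(b) and (c), the integrand exceeds $K_0/n$ on these edges. So the integral exceeds 1.

Otherwise, by \eqref{alt}, there is an edge $e$ of size $K_0$ such that either $\chi\ge1$ along $e$ or $K_0=n/2$. In both situations Proposition \ref{local} gives $\phi>\psi+\frac12\ge1$ on $e$. Proposition \ref{defect} gives $h\le\int_{\cR\setminus e}\phi$ and $\ell\ge\int_{e\cap\cP}\frac12$. By \eqref{charge},
\[\int\phi-\delta\ge\int_e\phi-\int_{e\cap\cP}\Big(\psi-\frac12\Big)>\int_e1\ge1 .\qedhere\]
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
For $n\le2d+1$ this is Lemma \ref{interp}. For $n\ge2d+2$, Propositions \ref{smallprop} and \ref{largeprop} verify the hypothesis of Proposition \ref{criterion} at every prime divisor of $X$. \qed

\section{Density of maps with a rational cycle}\label{dens}

The Bombieri--Lang conjecture asserts that the rational points of a positive-dimensional variety of general type over a number field are not Zariski dense.

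\subsection*{Proof of Theorem \ref{density}}
The maps in question form the image of $\tilde Y(k)$ under the dominant quasi-finite morphism $\tilde Y\to\Rat_d$. A slice gives an isomorphism $\tilde Y\cong\PGL_2\times Y$ over $\Q$. Hence these maps are Zariski dense if and only if $Y(k)$ is dense in $Y$. By Theorem \ref{main}, this holds unconditionally for $n\le2d+1$, and contradicts the conjecture for $n\ge2d+2$. \qed

\section{The degrees 2 and 3}\label{rest}

We have not solved Problem \ref{prob} for $d=2$ or $d=3$. The arguments of \S\S\ref{prelim}--\ref{action} apply in every degree, but the numerical estimates of \S\S\ref{ram}--\ref{large} use $d\ge4$. For example, when $(d,n)=(3,8)$ and $k=1$, the right side of \eqref{half} is $5/7$ instead of a number greater than 1. This bound concerns a degeneration in which the even and the odd points of the cycle form two clusters. It is natural to try replacing $V^\gamma$ in \eqref{omega} by a product in which the exponent of $z_i-z_j$ depends on $i-j$. The result of \cite{BCE} for $M_2(6)$ suggests that $2d+2$ may be the threshold in these degrees as well.

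\end{document}
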